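# Integers with restricted digits beyond the Bombieri–Vinogradov range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the distribution in arithmetic progressions of the integers whose base $b$ digits lie in a prescribed set. For every base and every set of at least two digits, we prove equidistribution on average over moduli beyond the square root of the number of such integers. The exponent does not depend on the base. It is $0.514$ for two digits, and it tends to the optimal value $1$ for long arithmetic progressions of digits. In particular, infinitely many integers written in base $b$ with the digits $0$ and $1$ have at most $2\log_2 b+2$ prime factors, and seven prime factors suffice in base ten.

## 1. Introduction

Fix a base $b\ge3$ and a set $D\subsetneq\{0,\dots,b-1\}$ of $m\ge 2$ digits. Let $\mathcal A$ be the set of positive integers all of whose base $b$ digits lie in $D$. Write $\mathcal A(X)$ for the number of its elements up to $X$, and $\mathcal A(X;q,a)$ for the number of these that are congruent to $a$ modulo $q$. We have
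$$\mathcal A(X)\asymp X^{\log m/\log b},$$
so $\mathcal A$ is very sparse when $b$ is large compared with $m$.

Let $\Delta$ be the greatest common divisor of the differences of the digits. Modulo integers coprime to $b\Delta$ there is no local obstruction to equidistribution. A basic problem, studied since the work of Erdős, Mauduit and Sárközy [EMS], is to find how large these moduli can be. Put
$$E(X;q)=\max_{x\le X}\ \max_a\Big|\mathcal A(x;q,a)-\frac{\mathcal A(x)}q\Big|.$$
We call $\lambda>0$ an *exponent of distribution* for $\mathcal A$ if for every $B\ge0$ there is $c>0$ such that
$$\sum_{\substack{q\le \mathcal A(X)^\lambda\\ (q,b\Delta)=1}}\tau(q)^B E(X;q)\ll \mathcal A(X)\exp\big(-c\sqrt{\log X}\big), \tag{1.1}$$
where $\tau$ is the divisor function.

No $\lambda>1$ has this property, because $E(X;q)\ge1/2$ for $q\ge2\mathcal A(X)>0$. The analog of the Bombieri–Vinogradov theorem is that every $\lambda<1/2$ has it. To our knowledge this was open for sparse digit sets, including the digits $0$ and $1$ in base ten. We prove it, and we pass the exponent $1/2$.

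**Theorem 1.1.** *If $m=2$, then $0.514$ is an exponent of distribution for $\mathcal A$, in every base $b\ge3$.*

The square root can also be passed with no assumption on the digits.

**Theorem 1.2.** *For every $b$ and $D$, the number $\frac12+m^{-21}$ is an exponent of distribution for $\mathcal A$.*

For structured digit sets we come close to the analog of the Elliott–Halberstam conjecture, however large the base is.

**Theorem 1.3.** *If $D$ is an arithmetic progression of length $m\ge3$, then every positive*
$$\lambda<1-\frac{\log\big(1+2\log(m+1)\big)}{\log m}$$
*is an exponent of distribution for $\mathcal A$.*

**Earlier work and consequences**

### 1.1. Distribution in residue classes

Erdős, Mauduit and Sárközy [EMS] treated individual moduli up to $\exp(c\sqrt{\log X})$. Konyagin [Kon] and Dartyge and Mauduit [DM00, DM01] reached a power of $X$ on average; see also Col [Col]. For dense digit sets the large sieve gives strong results. For instance, Maynard [May] reaches moduli of size about $X^{50/77}$ when one decimal digit is omitted. We claim no improvement in such dense cases.

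For sparse digit sets this approach loses strength as the base grows. With moduli up to $Q$, the large sieve sees about $2\log_bQ$ consecutive digits at a time. For $D=\{0,1\}$ one needs on the order of $b$ such windows, and one reaches $Q=X^{c/b}$. In the normalization (1.1) this is an exponent of order $(\log b)/b$, which tends to zero.

Eberhard and Varjú [EV] found the mixing time, for almost all $q$, of the random walk modulo $q$ that appends a random digit at each step. Their theorem concerns total variation distance, so it does not control an individual residue class. Theorem 1.1 does, and it gives the following.

**Corollary 1.4.** *For all but $O(Q\exp(-c\sqrt{\log Q}))$ integers $q\in(Q/2,Q]$ coprime to $b$, every residue class modulo $q$ contains a positive integer with at most $2\log_2q$ base $b$ digits, all equal to $0$ or $1$.*

By counting, at least $\log_2q$ digits are necessary.

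### 1.2. Almost primes

Dartyge and Mauduit [DM00] proved that infinitely many integers with digits $0$ and $1$ have a bounded number of prime factors, with a bound that grows linearly in $b$. We obtain a logarithmic bound.

**Corollary 1.5.** *Suppose that $\Delta=1$ and that some digit in $D$ is coprime to $b$. Let $\lambda$ be an exponent supplied by one of Theorems 1.1–1.3, and let $r\ge2$ be an integer with*
$$r>\frac{\log b}{\lambda\log m}+\frac27.$$
*Then $\gg\mathcal A(X)/\log X$ elements of $\mathcal A$ up to $X$ have at most $r$ prime factors, counted with multiplicity.*

For $D=\{0,1\}$ one can take $r\le2\log_2b+2$. One can take $r=5$ in base five and $r=7$ in base ten.

### 1.3. Proof methods

We bound the Fourier coefficients of the $N$-digit elements of $\mathcal A$ at rational points. The argument depends on the size of the coefficient.

- (Large coefficients, Section 3.) A coefficient exceeding $e^{-\varepsilon N}$ forces its frequency into one of a small number of short arcs. These frequencies are counted directly.

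- (Small coefficients, divisor counting, Section 4.) We dominate the remaining coefficients, with an exponential saving, by the nonnegative characteristic function of a random integer $Y$. The sum over all moduli then counts divisors of $Y$, of which there are few unless $Y=0$. We can therefore handle about $1/\mathbf P(Y=0)$ moduli, whatever their size.

- (Small coefficients, passing the square root, Sections 5 and 6.) Randomizing just under half of the digits and taking a difference gives every exponent below $1/2$. To go further, we show that each relevant frequency has a biased harmonic. We then add $\delta N$ random powers of $b$ in the unused positions. This lowers $\log\mathbf P(Y=0)$ by about $\delta N\log(1/\delta)$, at a cost that is only linear in $\delta$.

Comparing a Fourier product with a lazier one is an idea of Kahn, Komlós and Szemerédi [KKS] from the singularity problem for random matrices. The comparison with half of the coordinates is modeled on Bourgain, Vu and Wood [BVW]. Averaging collision probabilities over moduli by counting divisors appears in [EV] and in work of Breuillard and Varjú [BV]. Large values of lacunary exponential sums are a classical subject; see for instance [Gal].

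### 1.4. Notations

We write $e(t)=\exp(2\pi it)$, and $\|t\|$ is the distance from $t$ to the nearest integer. A starred sum runs over reduced residues. Constants may depend on $b$, $D$ and other fixed parameters, but not on $N$, $X$, the moduli or the frequency $\theta$. The same applies to $o(N)$ terms. We set
$$\mathcal A_N=\Big\{\sum_{i=0}^{N-1}d_ib^i: d_i\in D\Big\},\qquad f(t)=\frac1m\sum_{d\in D}e(dt),\qquad F_N(\theta)=\prod_{i=0}^{N-1}|f(b^i\theta)|.$$
Fourier inversion gives, for every residue $s$,
$$\Big|\#\{x\in\mathcal A_N:x\equiv s \bmod q\}-\frac{m^N}q\Big|\le\frac{m^N}q\sum_{a=1}^{q-1}F_N(a/q). \tag{1.2}$$

## 2. Proof of the distribution theorems from the main inputs

The large coefficients are harmless for every exponent below $1$.

**Proposition 2.1.** *Let $0<\lambda<1$ and $B\ge0$. There are $\varepsilon,c>0$ such that*
$$\sum_{\substack{1<q\le m^{\lambda N}\\(q,b\Delta)=1}}\frac{\tau(q)^B}{q}\ \sideset{}{^*}\sum_{\substack{a\bmod q\\F_N(a/q)>e^{-\varepsilon N}}}F_N(a/q)\ll e^{-c\sqrt N}.$$

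For the small coefficients, only the number of moduli will matter.

**Definition 2.2.** A number $\lambda\in(0,1)$ is *admissible* if for every $\varepsilon>0$ there is $c>0$ such that
$$\sum_{q\in\mathcal Q}\frac1q\sum_{\substack{a\bmod q\\F_N(a/q)\le e^{-\varepsilon N}}}F_N(a/q)\ll e^{-cN}, \tag{2.1}$$
uniformly over all sets $\mathcal Q$ of at most $m^{\lambda N}$ positive integers.

**Proposition 2.3.** *If $D$ is an arithmetic progression of length $m\ge 3$, then every $\lambda$ in the range of Theorem 1.3 is admissible.*

**Proposition 2.4.** *If $m=2$, some $\lambda>0.514$ is admissible. If $m\ge3$, some $\lambda>\frac12+m^{-21}$ is admissible.*

These propositions are proved in Sections 3, 4 and 6, respectively.

*Proof of Theorems 1.1, 1.2 and 1.3.* It suffices to prove (1.1) for $\lambda<\lambda_1$, where $\lambda_1$ is admissible. Suppose that $\lfloor X\rfloor$ has $N$ digits, so that $\mathcal A(X)\asymp m^N$. Fix $\kappa\in(\lambda/\lambda_1,1)$ and put $J=\lfloor\kappa N\rfloor$. For large $X$ we have
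$$Q:=\mathcal A(X)^\lambda\le m^{\lambda_1J}.$$
Define $r(q)=q^{-1}\sum_{a=1}^{q-1}F_J(a/q)$.

Let $x\le X$ be an integer. Sort the elements of $\mathcal A\cap[1,x]$ that are shorter than $x$ by their length and leading digit. Sort the others by the position and value of the first digit at which they differ from $x$. This partitions the set into translates of the sets $\mathcal A_j$ with $0\le j<N$, with at most $2b$ translates for each $j$.

For $j\ge J$ we have $F_j\le F_J$, so by (1.2) each translate has discrepancy at most $m^jr(q)$. For $j<J$, some translate of $\mathcal A_j$ lies in $\mathcal A_J$, so the discrepancy is at most $m^J(1/q+r(q))$. Hence
$$E(X;q)\ll m^Nr(q)+Nm^J/q.$$

We have $\sum_{q\le Q}\tau(q)^B/q\ll N^{O(1)}$, so the second term makes an acceptable contribution. For the first, we reduce the fractions to lowest terms and obtain
$$\sum_{\substack{q\le Q\\(q,b\Delta)=1}}\tau(q)^Br(q)\ll N^{O(1)}\sum_{\substack{1<q\le Q\\(q,b\Delta)=1}}\frac{\tau(q)^B}q\ \sideset{}{^*}\sum_{a\bmod q}F_J(a/q).$$
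Proposition 2.1 bounds the large coefficients in this sum. The others are bounded by (2.1), since $\tau(q)^B=e^{o(N)}$. The total is $O(e^{-c\sqrt N})$, which proves (1.1). ∎

*Proof of Corollary 1.4.* Take $D=\{0,1\}$, $N=\lfloor1.95\log_2Q\rfloor$ and $X=b^N-1$. Since $1.95\cdot0.514>1$, for large $Q$ we have $Q\le\mathcal A(X)^{0.514}$. Also $N\le2\log_2(Q/2)$. If $q\le Q$ and some class modulo $q$ is missed, then $E(X;q)\ge\mathcal A(X)/Q$. Theorem 1.1 bounds the number of such $q$. ∎

For Corollary 1.5 we use Richert's weighted sieve [Ric], in the form given by [HR, Theorem 9.3] and its proof. We write $\mathcal S_q$ for the set of multiples of $q$ in $\mathcal S$.

**Theorem 2.5 (Richert).** *Fix an integer $r\ge2$ and $0<\vartheta<1$ with $1/\vartheta<r-2/7$, and put $Q=X^\vartheta$. Let $\mathcal S\subset[1,X]$ be a set of at least $Q$ integers, all coprime to $b$. Suppose that, as $X\to\infty$,*
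$$\sum_{\substack{q\le Q\\(q,b)=1}}\tau(q)^2\Big||\mathcal S_q|-\frac{|\mathcal S|}q\Big|+\sum_{\substack{Q^{1/5}\le p\le Q\\p\text{ prime}}}|\mathcal S_{p^2}|\ll\frac{|\mathcal S|}{(\log X)^3}.$$
*Then $\gg|\mathcal S|/\log X$ elements of $\mathcal S$ have at most $r$ prime factors, counted with multiplicity.*

*Proof of Corollary 1.5.* We may assume that $X=b^{N+1}$. Choose $d_0\in D$ coprime to $b$, and let
$$\mathcal S=\{d_0+bx:x\in\mathcal A,\ x<b^N\}\subset\mathcal A.$$
Choose $\vartheta<\lambda\log m/\log b$ with $1/\vartheta<r-2/7$. Divisibility of $d_0+bx$ by a modulus coprime to $b$ places $x$ in one residue class. Hence (1.1) bounds the first sum in Theorem 2.5.

By (1.2) and the partition used above, the second sum is
$$\ll Nm^N\sum_{Q^{1/5}\le p\le Q}\frac1{p^2}\sum_{a\bmod p^2}F_N(a/p^2).$$
Fix a small $\beta>0$ and take $\varepsilon$ from Lemma 3.1 below. By that lemma, the coefficients exceeding $e^{-\varepsilon N}$ contribute to the double sum
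$$\ll e^{\beta N}\sum_{Q^{1/5}\le p\le Q}(b^{-N}+p^{-2})\ll e^{\beta N}(Qb^{-N}+Q^{-1/5}).$$
This is exponentially small if $\beta$ is small enough. There are at most $m^{\lambda N}$ moduli $p^2$, and $\lambda$ is admissible, so (2.1) bounds the other coefficients. Theorem 2.5 now applies. ∎

## 3. Treatment for large coefficients: covering by short arcs

We have $|f(t)|=1$ exactly when $\Delta t\in\mathbb Z$. By compactness there is $c_0>0$ such that
$$|f(t)|\le e^{-c_0}\quad\text{whenever}\quad\|\Delta t\|\ge\frac1{2b}. \tag{3.1}$$

**Lemma 3.1.** *For every $\beta>0$ there is $\varepsilon>0$ such that, for all $\ell\ge1$, the set $\{\theta\in\mathbb R/\mathbb Z:F_\ell(\theta)\ge e^{-\varepsilon\ell}\}$ is covered by at most $\Delta e^{\beta\ell}$ arcs of length $b^{-\ell}$.*

*Proof.* Let $t_i\in(-1/2,1/2]$ be congruent to $\Delta b^i\theta$ modulo $1$, and put $n_i=bt_i-t_{i+1}$. Then $n_i$ is an integer with $|n_i|\le b$, and it vanishes if $|t_i|<1/(2b)$.

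By (3.1), at most $\varepsilon\ell/c_0$ of $n_0,\dots,n_{\ell-1}$ are nonzero. For small $\varepsilon$, the usual entropy bound for binomial sums shows that there are at most $e^{\beta\ell}$ such sequences. Finally,
$$t_0=\sum_{i<\ell}n_ib^{-i-1}+t_\ell b^{-\ell},$$
so each sequence confines $\Delta\theta$ to an arc of length $b^{-\ell}$. ∎

*Proof of Proposition 2.1.* Put $\gamma=(1-\lambda)/2$. Let $\varepsilon_0$ be given by Lemma 3.1 with $\beta=(\gamma\log b)/4$, and set $\varepsilon=\varepsilon_0/2$. Let $T_k$ be the part of the sum with $b^{k-1}<q\le b^k$. Only $k\le\lambda N+1$ can occur, and in this part $\tau(q)^B\ll b^{\gamma k/4}$. We bound $T_k$ in two ways.

The first is the argument used for small moduli in [EMS]. If $\theta=a/q$ occurs in $T_k$, then $\|\Delta b^i\theta\|\ge b^{-k}$ for every $i$. As long as this distance is below $1/(2b)$, it is multiplied by $b$ when $i$ increases by one. Thus (3.1) applies at least once among any $k$ consecutive indices, and
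$$T_k\ll b^{2k}\exp(-c_0\lfloor N/k\rfloor). \tag{3.2}$$

For the second bound, let $\ell=\lfloor(1+\gamma)k\rfloor$. Then $\ell\le2k$, and $\ell\le N$ for large $N$. There are at least $N/(2\ell)$ disjoint windows of $\ell$ consecutive positions. So if $F_N(\theta)>e^{-\varepsilon N}$, then $F_\ell(b^i\theta)\ge e^{-\varepsilon_0\ell}$ for some $i<N$.

Multiplication by $b^i$ permutes the reduced fractions with denominator $q$. Fractions with denominators at most $b^k$ are $b^{-2k}$-separated. By Lemma 3.1, the number of fractions occurring in $T_k$ is therefore $O(Ne^{\beta\ell}b^{2k-\ell})$. This gives
$$T_k\ll b^{\gamma k/4}\,b^{-k}\,Ne^{2\beta k}b^{(1-\gamma)k}=Nb^{-\gamma k/4}. \tag{3.3}$$

We conclude by using (3.2) for $k\le c_1\sqrt N$, with $c_1$ a small constant, and (3.3) for larger $k$. ∎

## 4. Treatment for small coefficients: comparison and divisor counting

Call $\Phi$ a *test function* if $\Phi(\theta)=\mathbf E\,e(\theta Y)\ge0$ for all $\theta$, where $Y$ is a random integer with $\mathbf E|Y|\ll b^{2N}$. Note that $\int_0^1\Phi=\mathbf P(Y=0)$.

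**Lemma 4.1.** *Let $0<\lambda<\lambda_1<1$ and $0<\sigma<1$. Suppose that for each large $N$ there is a family of $e^{o(N)}$ test functions, each with integral at most $m^{-\lambda N}$, such that every $\theta$ with $F_N(\theta)\ge m^{-\lambda_1N}$ satisfies*
$$F_N(\theta)^{1-\sigma}\le e^{o(N)}\Phi(\theta)$$
*for some $\Phi$ in the family. Then $\lambda$ is admissible.*

*Proof.* Let $|\mathcal Q|\le m^{\lambda N}$. For each function in the family, orthogonality gives
$$\sum_{q\in\mathcal Q}\frac1q\sum_{a\bmod q}\Phi(a/q)=\sum_{q\in\mathcal Q}\mathbf P(q\mid Y)\le|\mathcal Q|\,\mathbf P(Y=0)+\mathbf E\big[\tau(|Y|)\mathbf 1_{Y\ne0}\big]\le e^{o(N)}. \tag{4.1}$$
The last step uses Jensen's inequality and the bound $\tau(n)\ll_\eta n^\eta$ for every $\eta>0$.

In (2.1), the coefficients below $m^{-\lambda_1N}$ contribute at most $m^{(\lambda-\lambda_1)N}$. Every other coefficient satisfies
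$$F_N(\theta)\le e^{-\sigma\varepsilon N}F_N(\theta)^{1-\sigma}\le e^{-\sigma\varepsilon N+o(N)}\sum_\Phi\Phi(\theta).$$
Since the test functions are nonnegative, (4.1) bounds their total contribution by $e^{-\sigma\varepsilon N+o(N)}$. ∎

For a progression of digits, a single test function is enough.

*Proof of Proposition 2.3.* We have $|f(t)|^2=g(\Delta t)$, where $g(t)=\sin^2(\pi mt)/(m^2\sin^2\pi t)$. Put $A=(m^2-1)/3$. We claim that
$$g(t)(1+A\sin^2\pi t)\le1. \tag{4.2}$$
By symmetry we may assume that $0\le t\le1/2$. If $t\ge1/m$, then $g(t)\le1/4$ and $Ag(t)\sin^2\pi t\le1/3$, which suffices. If $t\le1/m$, concavity gives $\sin(\pi jt)\ge(j/m)\sin(\pi mt)\ge0$ for $0\le j\le m$. Hence
$$1-g(t)=\frac2{m^2}\sum_{j,j'=0}^{m-1}\sin^2\big(\pi(j-j')t\big)\ge\frac{2\sin^2(\pi mt)}{m^4}\sum_{j,j'=0}^{m-1}(j-j')^2=Ag(t)\sin^2\pi t.$$
This proves (4.2).

Now let
$$\varphi(t)=\Big(1+\frac{m^2}4\sin^2\pi t\Big)^{-1/2}.$$
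Since $m^2/4<A$, there is $\sigma>0$ with $\log(1+m^2s/4)\le(1-\sigma)\log(1+As)$ for $0\le s\le1$. By (4.2) we get $|f(t)|^{1-\sigma}\le\varphi(\Delta t)$.

The function $\varphi$ is a geometrically convergent power series in $\cos^2\pi t$ with nonnegative coefficients, and $\varphi(0)=1$. It is therefore the characteristic function of a random integer with finite mean. Thus
$$\Phi(\theta)=\prod_{i<N}\varphi(\Delta b^i\theta)$$
is a test function, and $F_N^{1-\sigma}\le\Phi$.

It remains to bound its integral. Each superlevel set of $\varphi$ is an arc, and $\sin\pi t\ge2t$ on $[0,1/2]$. Hence for every $x$,
$$\frac1b\sum_{j=0}^{b-1}\varphi\Big(\frac{x+j}b\Big)\le\frac1b+\int_0^1\varphi\le\frac1m+2\int_0^{1/2}\frac{dt}{\sqrt{1+m^2t^2}}\le\frac{1+2\log(m+1)}m=:\nu.$$
It follows that $\int_0^1\varphi(t)G(bt)\,dt\le\nu\int_0^1G$ for every nonnegative $G$ of period $1$. The substitution $t=\Delta\theta$ preserves Lebesgue measure on the circle, so iteration gives $\int_0^1\Phi\le\nu^N$. In the stated range of $\lambda$ we have $\nu\le m^{-\lambda}$, and Lemma 4.1 applies. ∎

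## 5. Treatment for small coefficients: two lemmas on lacunary sums

We now allow arbitrary digit sets. Define
$$(y_0,w)=\begin{cases}(7/10,\ 11/2)&\text{if }m=2,\\ \big(m^{-1/2}e^{-1/(16m)},\ 20\big)&\text{if }m\ge3.\end{cases}$$
In both cases $y_0<m^{-1/2}$. The first lemma finds a biased harmonic whenever the coefficient is at least $y_0^N$.

**Lemma 5.1.** *Suppose that $y=F_N(\theta)^{1/N}\ge y_0$. Then*
$$z:=\max_{1\le h\le3b}\Big|\frac1N\sum_{i<N}e(hb^i\theta)\Big|\ge y^w.$$

*Proof.* Write $\langle\cdot\rangle$ for the average over $0\le i<N$. Put $U_i=m|f(b^i\theta)|^2\in(0,m]$ and $v=y^2$, so that $\langle\log U\rangle=\log(mv)$. Expanding the square and using the arithmetic–geometric mean inequality, we get
$$mv\le\langle U\rangle\le1+(m-1)z. \tag{5.1}$$

**Case 1: $m\ge3$.** We must show that $z\ge v^{10}$. On the interval $m^{-1/2}\le v\le1$ we have $(mv-1)/(m-1)\ge v^3$, because this holds at both endpoints and $v^3$ is convex. So (5.1) suffices there.

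Suppose that $v<m^{-1/2}$. The equation $d_1+d_2=d_3+d_4$ has at least $2m^2-m$ solutions in $D$. Expanding the fourth power therefore gives $\langle U^2\rangle\ge3/2-m^2z$. For $0<u\le m$ we have
$$u-1-\log u=\int_1^u\frac{s-1}s\,ds\ge\frac{(u-1)^2}{2m}.$$
Since $\log(mv)\ge-1/(8m)$, these estimates and (5.1) give
$$\frac12-(m^2+2m)z\le\langle(U-1)^2\rangle\le2m\Big(mz+\frac1{8m}\Big).$$
Hence $z\ge1/(16m^2)\ge m^{-5}\ge v^{10}$.

**Case 2: $m=2$.** We must show that $z\ge v^{11/4}$ for $0.49\le v\le1$. By (5.1) we have $z\ge2v-1$. We also have $U_i=1+\cos(2\pi\Delta b^i\theta)$. The inequality $\log(1+s)\le s-s^2/2+s^3/3$, valid for $s>-1$, gives
$$\log(1+\cos t)\le-\frac14+\frac54\cos t-\frac14\cos2t+\frac1{12}\cos3t.$$
Averaging, we obtain
$$z\ge\frac{12}{19}\Big(\log(2v)+\frac14\Big).$$

At $v=0.49$ and $v=0.68$, this lower bound exceeds $0.145$ and $0.352$, respectively. The corresponding values of $v^{11/4}$ are below $0.141$ and $0.347$. The lower bound is concave and $v^{11/4}$ is convex, so the claim holds on $[0.49,0.68]$. On $[0.68,1]$ the same comparison of endpoints gives $2v-1\ge v^{11/4}$. ∎

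The second lemma shows that carries create few coincidences between sums of powers of $b$.

**Lemma 5.2.** *For any integer $W$ and any $k\ge1$, the equation $b^{j_1}+\dots+b^{j_k}=W$ has at most $k!\,(6/5)^k$ solutions in nonnegative integers.*

*Proof.* Given a solution, start with $k$ labeled one-vertex trees of values $b^{j_1},\dots,b^{j_k}$. As long as there are $b$ roots of equal value, join them under a new root whose value is their sum. At the end, the values of the roots form the base $b$ expansion of $W$. Their number is the digit sum $s$ of $W$.

List the trees in nondecreasing order of value. This list of leaf-labeled trees determines the solution: the values of the roots are determined by $W$, and the value of a leaf is determined by its root and its depth.

Consider leaf-labeled trees in which each internal vertex has $b$ unordered children. Their exponential generating function satisfies $T(x)=x+T(x)^b/b!$. Since $5/6+1/b!\le1$, induction on the height gives $T(5/6)\le1$. The number of lists is therefore at most
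$$k!\,[x^k]\,T(x)^s\le k!\,(6/5)^k.\qquad∎$$

## 6. Treatment for small coefficients: proof of Proposition 2.4

### 6.1. Choice of parameters

Let $\delta=1/100$ if $m=2$, and $\delta=m^{-21}$ if $m\ge3$. Put
$$\rho_0=\frac12-w\delta,\qquad H(\rho)=\rho\log m+\delta+\delta\log\frac{5(1-\rho)}{6\delta},$$
and
$$\lambda_1=\frac{\min\{H(\rho_0),\ \log(1/y_0)\}}{\log m}<1.$$

If $m=2$, then $H(\rho_0)=0.445\log2+0.01(1+\log46.25)>0.3567$ and $\log(1/y_0)>0.3566$. Since $0.514\log2<0.3563$, we have $\lambda_1>0.514$.

If $m\ge3$, then
$$H(\rho_0)\ge\Big(\frac12+\delta\Big)\log m+\delta\Big(1+\log\frac5{12}\Big)>\Big(\frac12+\delta\Big)\log m.$$
Also $1/(16m)>\delta\log m$. Hence $\lambda_1>\frac12+m^{-21}$.

It is therefore enough to show that every positive $\lambda<\lambda_1$ is admissible. Choose $\sigma>0$ so small that $\rho=\rho_0-\sigma$ is positive and $H(\rho)>\lambda\log m$. We verify the hypotheses of Lemma 4.1.

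### 6.2. The test functions

Put $L=\lceil\sqrt N\rceil$ and $k=\lfloor\delta N\rfloor$. Divide $\{0,\dots,N-1\}$ into at most $L$ consecutive *runs* of length $L$, the last possibly shorter. Let $R$ be a union of runs with
$$\big||R|-\rho N\big|\le N^{4/5}, \tag{6.1}$$
let $S$ be its complement, and let $1\le h\le3b$. Define the random integer
$$Z=\sum_{i\in R}d_ib^i+h\sum_{s=1}^kb^{j_s},$$
where the $d_i$ are uniform on $D$, the $j_s$ are uniform on $S$, and all are independent.

The difference of two independent copies of $Z$ gives the test function
$$\Phi_{R,h}(\theta)=\prod_{i\in R}|f(b^i\theta)|^2\cdot\Big|\frac1{|S|}\sum_{j\in S}e(hb^j\theta)\Big|^{2k}. \tag{6.2}$$
There are at most $3b\,2^L=e^{o(N)}$ of these functions.

**Lemma 6.1.** *We have $\int_0^1\Phi_{R,h}\le\exp(-H(\rho)N+o(N))$.*

*Proof.* The integral equals $\sum_x\mathbf P(Z=x)^2$, which is at most $\max_x\mathbf P(Z=x)$. Grouping the terms of $Z$ by runs, we write
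$$Z=\sum_ru_rb^{rL},\qquad0\le u_r\le3kb^L.$$

Once $Z$ and $u_0,\dots,u_{r-1}$ are known, $u_r$ is determined modulo $b^L$. So each value of $Z$ arises from at most $(3k+1)^L=e^{o(N)}$ sequences $(u_r)$. Each sequence determines all the digits $d_i$ for $i\in R$, as well as the sum $\sum_sb^{j_s}$. By Lemma 5.2,
$$\mathbf P(Z=x)\le e^{o(N)}m^{-|R|}\,k!\Big(\frac6{5|S|}\Big)^k.$$
Stirling's formula and (6.1) complete the proof. ∎

### 6.3. Domination

**Lemma 6.2.** *If $F_N(\theta)\ge y_0^N$, then there are $R$ and $h$ as above with*
$$\Phi_{R,h}(\theta)\ge e^{-o(N)}F_N(\theta)^{1-\sigma}.$$

*Proof.* Write $F=F_N(\theta)$, and let $h$ attain the maximum $z$ in Lemma 5.1. Put each run into $R$ independently with probability $\rho$.

The nonnegative random variable $-\sum_{i\in R}\log|f(b^i\theta)|$ has mean $\rho\log(1/F)$. By Markov's inequality, with probability at least $1-\rho/(\rho+\sigma/2)\ge\sigma$ we have
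$$\prod_{i\in R}|f(b^i\theta)|^2\ge F^{2\rho+\sigma}. \tag{6.3}$$

Both $|R|$ and $\sum_{j\in S}e(hb^j\theta)$ have variance $O(L^3)=O(N^{3/2})$. By Chebyshev's inequality, with probability $1-O(N^{-1/10})$ both are within $N^{4/5}$ of their means. For large $N$ we can thus choose $R$ satisfying (6.1), (6.3) and
$$\Big|\frac1{|S|}\sum_{j\in S}e(hb^j\theta)\Big|\ge z-O(N^{-1/5}).$$

By Lemma 5.1 we have $z\ge F^{w/N}\ge y_0^w$, so $z$ is bounded away from zero. The second factor in (6.2) is therefore at least $e^{-o(N)}z^{2k}\ge e^{-o(N)}F^{2w\delta}$. The lemma follows, since $2\rho+\sigma+2w\delta=1-\sigma$. ∎

*Proof of Proposition 2.4.* By Lemma 6.1 and the choice of $\rho$, each test function has integral at most $m^{-\lambda N}$ for large $N$. Since $m^{-\lambda_1}\ge y_0$, Lemma 6.2 gives the required domination. Lemma 4.1 shows that $\lambda$ is admissible. ∎

## 7. Further remarks and directions

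We have not optimized the constants $0.514$ and $m^{-21}$. Test functions that combine several harmonics should improve both.

It is natural to expect that every $\lambda<1$ is an exponent of distribution for every digit set. We do not prove this. For two digits in a large base, the heuristic that $F_N$ has average size about $(2/\pi)^N$ at rational points suggests that arguments based on (1.2) stop near $\log_2(\pi/2)\approx0.65$. Going further would then require cancellation between Fourier coefficients.
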